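\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\mco}{\mathcal O}
\newcommand{\mck}{\mathcal K}
\newcommand{\mcg}{\mathcal G}
\newcommand{\ed}{{\rm d}}
\newcommand{\im}{{\rm i}}
\newcommand{\zb}{\bar z}
\newcommand{\p}{\varphi}
\newcommand{\U}{\operatorname{U}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Harmonic tori and fractional uniton charge]{Harmonic tori in compact Lie groups and fractional uniton charge}
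\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which harmonic tori in a compact simple Lie group are obtained from tori of finite type by adding unitons within the group. A loop algebra valued formal Killing field leads to a rational invariant, the uniton charge. It vanishes exactly for tori of finite type, and it is an integer exactly when the torus can be reduced to finite type. Its denominator divides a comark of the group, and so is at most six.

The charge can be fractional. We construct an explicit harmonic map of charge $\frac12$ from the square torus to $\SO(15)$. The genus one analogue of the uniton theorem for harmonic spheres is therefore false for $\SO(n)$ and $\Spin(n)$ with $n\geq15$, and for $E_8$.

After passing to a finite cover of the torus, the analogue holds in every compact Lie group and every compact symmetric space.
\end{abstract}
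\maketitle
\tableofcontents

\section{Introduction}
A harmonic map from a Riemann surface to a compact Lie group $G$ is described by a family of flat connections with a spectral parameter $\lambda$. Two harmonic maps are \textbf{uniton equivalent} when their families differ by a $G$-valued gauge transformation which is a Laurent polynomial in $\lambda$. Adding a uniton \cite{Uhlenbeck} and taking a flag transform \cite{BR} are the basic instances. Every harmonic sphere is uniton equivalent to a constant, and the classification in genus zero rests on this fact \cite{Uhlenbeck}\cite{Segal}\cite{Valli88}\cite{BG}.

In genus one the basic solutions are the maps of \textbf{finite type}, which come from commuting Lax flows on a finite dimensional space. The theory begins with \cite{PS89}\cite{Hitchin}. Burstall, Ferus, Pedit \& Pinkall proved that a harmonic torus with semisimple $(1,0)$-derivative is of finite type \cite{BFPP}. Without this hypothesis, harmonic tori were classified for spheres and complex projective spaces \cite{Burstall}, and for some further targets of small dimension \cite{Udagawa}. The classification problem for general compact symmetric spaces is set out by Udagawa \& Ohnita \cite{UO}.

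Pacheco found harmonic tori in $\mathbb{H}P^n$ which are neither of finite type nor of finite uniton number \cite{Pacheco}. The two constructions must therefore be combined; their interaction is studied in \cite{CP}. This leaves the following form of the problem.
\begin{equation}\tag{$\star$}
\text{\emph{Is every harmonic torus uniton equivalent to a torus of finite type?}}
\end{equation}
We have two aims:
\begin{enumerate}[\qquad a)]
\item to find the complete obstruction to $(\star)$ in every compact simple Lie group, and to show that it can be nonzero,
\item to prove that $(\star)$ holds on a finite cover of the torus, for all compact Lie groups and symmetric spaces.
\end{enumerate}
No assumption is made on the derivative of the map. The results are summarized in the next subsections.

\subsection{Formal Killing field}
Fox \& Wang organize the higher-order Jacobi fields of a constant mean curvature surface into a recursively defined formal Killing field \cite{FW}, building on \cite{PS89}\cite{BFPP}. Its coefficients are singular at the umbilics. They become smooth after twisting by line bundles, and the singularities obstruct finite type.

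A similar picture holds for arbitrary harmonic tori. A recursion produces a formal Killing field $Y$ which is regular only with respect to a twisted bundle of lattices, Prop.~\ref{prop:Y}. Subtracting $\lambda^{-1}Y\ed z$ from the family of connections leaves a flat connection with bounded monodromy in the loop group. The degree of the twist is our invariant, and the monodromy controls it.

\subsection{Uniton charge}
The degree of the twist, divided by a Dynkin index, is the \textbf{uniton charge} $\nu(\p)\in\mathbb Q_{\geq0}$, Defn.~\ref{defn:charge}.

\medskip\noindent
\textbf{Theorem~\ref{thm:main}.} [Integrality criterion]
\emph{Let $\p$ be a harmonic torus in a compact simple Lie group $G$, and let $k$ be the denominator of $\nu(\p)$.
\begin{enumerate}[\qquad a)]
\item $\p$ is of finite type if and only if $\nu(\p)=0$.
\item $\p$ is uniton equivalent to a torus of finite type if and only if $k=1$.
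\item The pull-back of $\p$ to a $d$-fold covering torus is uniton equivalent to a torus of finite type if and only if $k$ divides $d$.
\item $k$ divides one of the comarks of $G$.
\end{enumerate}}

The resulting bounds are as follows.
\[
\begin{array}{c|ccccc}
G& A_r,\,C_r& B_r,\,D_r,\,G_2&F_4,\,E_6&E_7&E_8\\ \hline
k\leq&1&2&3&4&6
\end{array}
\]
The same denominators occur for the Chern-Simons invariants of flat bundles on the $3$-torus \cite{Witten}\cite{BFM}. That theory suggested the obstruction, although our proof does not use it.

\subsection{Symmetric spaces}
For an involution $\sigma$ of $G$, the components of $N_\sigma=\{x\in G\mid\sigma(x)=x^{-1}\}$ are totally geodesic symmetric spaces. Up to finite covering, every compact symmetric space arises in this way.

\medskip\noindent
\textbf{Theorem~\ref{thm:symmetric}.} [Reduction on a finite cover]
\emph{Let $G$ be a compact connected Lie group. A harmonic torus in $N_\sigma$ becomes, on a finite cover, uniton equivalent to a torus of finite type in $N_\sigma$.}

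\subsection{Fractional charge}
The answer to $(\star)$ on the torus itself is negative.

\medskip\noindent
\textbf{Theorem~\ref{thm:example}.} [Charge one half]
\emph{Let $G$ be $\SO(n)$ or $\Spin(n)$ with $n\geq15$, or $E_8$. There exists a harmonic map $\C/\Z[\im]\to G$ with $\nu=\frac12$. It is not uniton equivalent to any torus of finite type in $G$, even after passing to the adjoint group.}

\subsection{Further research}
We do not know whether denominators larger than $2$ occur, or whether fractional charge occurs in $G_2,F_4,E_6,E_7$, or in $\SO(n)$ for $7\leq n\leq14$. We also do not attempt to factor the uniton equivalences of Thms.~\ref{thm:main}, \ref{thm:symmetric} into individual flag transforms.

\part{Formal Killing field}
\section{Harmonic maps and lattice bundles}\label{sec:lattices}
In this section we fix notation and recall Segal's description of unitons by lattices \cite{Segal}.

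\subsection{Structure equation}
Let $T=\C/\Lambda$ with coordinate $z=x+\im y$. Let $G$ be a compact connected Lie group with Lie algebra $\g$, and let $V$ be a unitary representation. For $\p:T\to G$, write $\frac12\p^{-1}\ed\p=-\Theta\,\ed z+\Theta^*\ed\zb$ and set
\begin{equation}\label{eq:family}
\nabla=\ed+(\lambda^{-1}-1)\Theta\,\ed z-(\lambda-1)\Theta^*\ed\zb.
\end{equation}
With $D=\ed+\frac12\p^{-1}\ed\p$ we have $\nabla_z=D_z+\lambda^{-1}\Theta$ and $\nabla_{\zb}=D_{\zb}-\lambda\Theta^*$. The map $\p$ is harmonic if and only if $\nabla$ is flat for all $\lambda$ \cite{Uhlenbeck}, that is,
\begin{equation}\label{eq:structure}
D_{\zb}\Theta=0,\qquad [D_z,D_{\zb}]=[\Theta,\Theta^*].
\end{equation}
We assume this from now on. The constructions below use only $\Theta$. Thus $V$ may also be a representation of a finite cover of $G$.

Let $LG$ be the group of loops $S^1\to G$ which are Laurent polynomials in $\lambda$. Let $\Omega G$ be the subgroup with $g(1)=1$. Families of loops are understood to have bounded degree in $\lambda^{\pm1}$.

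\begin{defn}
Two harmonic maps $\p,\p':T\to G$ are \textbf{uniton equivalent} if $\nabla'=g^{-1}\nabla g$ for a smooth map $g:T\to\Omega G$. Then $\p'=\p\,g(-1)$ up to left translation.
\end{defn}

\begin{defn}[\cite{BFPP}]\label{defn:ft}
A \textbf{formal Killing field} is a formal Laurent series in $\lambda$, with smooth $\g^\C$-valued coefficients, which commutes with $\nabla$. The map $\p$ is of \textbf{finite type} if there is a Killing field $\xi=\sum_{|j|\leq m}\xi_j\lambda^j$ on $\C$, $m\geq1$, which is $\g$-valued for $|\lambda|=1$ and satisfies $\xi(1)=0$ and $\xi_{-m}=c\,\Theta$ for a constant $c\neq0$.
\end{defn}

\subsection{Lattice bundles}
Set $\mco=\C[[\lambda]]$, $\mck=\C((\lambda))$, $V_\mco=V\otimes\mco$ and $V_\mck=V\otimes\mck$. A lattice is an $\mco$-submodule $L$ with $\lambda^mV_\mco\subset L\subset\lambda^{-m}V_\mco$ for some $m$. We use the following facts, \cite[Ch.~8]{PrS}\cite[\S\S1.2, 1.6]{Zhu}.

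\begin{enumerate}[\quad({L}1)]
\item Every lattice is $gV_\mco$ for a unique $g\in\Omega\U(V)$. If $G\subset\U(V)$ and the lattice is $qV_\mco$ with $q\in G^\C(\mck)$, then $g\in\Omega G$. We call these $G$-\textbf{lattices}.
\item The $G$-lattices lying between two fixed lattices $L'\subset L$ form a closed subvariety of the Grassmannian of $L/L'$.
\item $\Omega G$ is homotopy equivalent to the space of continuous based loops.
\end{enumerate}

\begin{defn}
A \textbf{lattice bundle} is a family of lattices $L$ over $T$ such that, for some $m$, $L/\lambda^mV_\mco$ is a smooth subbundle of the trivial bundle $\lambda^{-m}V_\mco/\lambda^mV_\mco$. Its \textbf{degree} is the degree of this subbundle. It is \textbf{holomorphic} if $\nabla_{\zb}$ preserves its sections, and \textbf{admissible} if $\lambda\nabla_z$ does so too.
\end{defn}

The loop $g$ in (L1) is computed from an orthonormal basis of $L\ominus\lambda L$. Hence a lattice bundle is $gV_\mco$ with $g$ smooth, and $L/\lambda L$ is smoothly trivial. The definition gives
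\begin{equation}\label{eq:deg}
\deg L-\deg L'=\deg(L/L')\ \text{ for }L'\subset L,\qquad
\deg(gL)=\deg L+\deg(gV_\mco).
\end{equation}
In particular $\deg\lambda L=\deg L$. The degree also makes sense for continuous families over any closed oriented surface.

Suppose $G$ is simple and $V$ is nontrivial. The \textbf{Dynkin index} $j_V>0$ is the integer by which $\pi_3(G)=\Z$ maps to $\pi_3(\U(V))=\Z$. The latter group is $\pi_2(\Omega\U(V))$. It is generated by the sphere of lattices $\ell+\lambda V_\mco$, with $\ell$ a line in a fixed plane, and this family has degree $\pm1$. Thus a suitable generator of $\pi_2(\Omega G)$ has degree $j_V$ in every $V$. Each component of $\Omega G$ is simply connected and is a translate of the identity component. It follows that
\begin{equation}\label{eq:index}
\deg(gV_\mco)\in j_V\Z\qquad\text{for all }g:T\to\Omega G.
\end{equation}

\begin{lem}\label{lem:admissible}
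If $gV_\mco$ is admissible, then $g^{-1}\nabla g$ is again of the form \eqref{eq:family}.
\end{lem}
\begin{proof}
Write $g^{-1}\nabla g=\ed+\omega_z\ed z+\omega_{\zb}\ed\zb$. By admissibility, $\lambda\omega_z$ and $\omega_{\zb}$ are polynomials in $\lambda$. On the unit circle $\omega_{\zb}=-\omega_z^*$, so $\omega_z$ involves only $\lambda^{-1}$ and $\lambda^0$. It vanishes at $\lambda=1$.
\end{proof}

\subsection{Semistable lattice bundles}
A holomorphic bundle $E\to T$ of degree zero is semistable if it has no subbundle of positive degree. Otherwise its maximal destabilizing subbundle $F$ has positive degree and satisfies $\operatorname{Hom}(F,E/F)=0$.

\emph{A flat bundle on $T$ is semistable.} Indeed, covariant differentiation along $\partial_z$ would induce a holomorphic map $F\to E/F$. This map vanishes, so $F$ would be flat and of degree zero.

\begin{defn}
A holomorphic lattice bundle $L$ is \textbf{semistable} if $L/\lambda L$ is semistable for the holomorphic structure $\nabla_{\zb}$.
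\end{defn}

The descent in part a) below is Valli's energy argument \cite{Valli88}\cite{Valli89}. It parallels Langton's semistable reduction \cite{Langton}.

\begin{prop}\label{prop:descent}
\hfill
\begin{enumerate}[\qquad a)]
\item There exists an admissible semistable lattice bundle. Its degree is positive unless $V_\mco$ is semistable.
\item All semistable lattice bundles have the same degree, denoted $t_V(\p)$.
\end{enumerate}
\end{prop}
\begin{proof}
a) Suppose $(V,D_{\zb})$ is not semistable, and let $F$ be the maximal destabilizing subbundle. The holomorphic endomorphism $\Theta$ preserves $F$. Hence $F+\lambda V_\mco=gV_\mco$ is admissible, where $g=\pi_F+\lambda\pi_F^\perp$, and it has degree $\deg F>0$.

Write $\Theta$ in blocks with respect to $F\oplus F^\perp$, and set $\beta=\pi_F^\perp D_z\pi_F$. The family $g^{-1}\nabla g$ has $\Theta'=\Theta_{11}+\Theta_{22}+\beta$. By the Chern-Weil formula and \eqref{eq:structure},
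\[
\pi\deg F=\int_T\big(|\Theta_{12}|^2-|\beta|^2\big)\ed x\,\ed y
=\int_T\big(|\Theta|^2-|\Theta'|^2\big)\ed x\,\ed y .
\]
Thus $\int|\Theta|^2$ drops by at least $\pi$, and the process stops after finitely many steps. The degrees add by \eqref{eq:deg}.

b) Let $L,L'$ be semistable. After scaling by a power of $\lambda$, assume $\lambda^mL\subset L'\subset L$. The bundles $L/\lambda^mL$ and $\lambda^{-m}L'/L'$ are iterated extensions of semistable bundles of degree zero, so they are semistable of degree zero. The bundle $L/L'$ is a quotient of the first and a subbundle of the second. Its degree is therefore zero.
\end{proof}

\section{Recursion for the formal Killing field}\label{sec:recursion}
We now construct the formal Killing field, and convert $(\star)$ into a fixed point problem for lattices. In this section $G\subset\U(V)$.

\subsection{Normal form}
Let $U\to T$ be a flat unitary bundle, and write $\partial_z,\partial_{\zb}$ for its covariant derivatives. Decompose the smooth sections as $\mathcal H\oplus\mathcal H^\perp$, where $\mathcal H$ consists of the parallel sections. Parallel endomorphisms preserve this decomposition.

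\begin{lem}\label{lem:fourier}
Let $B=\sum_{j\geq0}B_j\lambda^j$ be a series of parallel endomorphisms with $B_0$ nilpotent. Then $\partial_{\zb}+B_0$ is bijective on $\mathcal H^\perp$. Every formal Laurent series of sections annihilated by $\partial_{\zb}+B$ is parallel.
\end{lem}
\begin{proof}
The bundle $U$ is a sum of flat line bundles, and Fourier expansion shows that $\partial_{\zb}$ is bijective on $\mathcal H^\perp$. Adding a commuting nilpotent operator preserves bijectivity. For the second claim, apply the first to the lowest coefficient of the $\mathcal H^\perp$-component.
\end{proof}

\begin{prop}\label{prop:Y}
Let $L_*$ be an admissible semistable lattice bundle. There exist a flat unitary bundle $U$, a smooth $\mco$-linear isomorphism $h:U\otimes\mco\to L_*$, and commuting power series $B,C$ of parallel endomorphisms of $U$, with $B_0$ nilpotent, such that
\begin{equation}\label{eq:normal}
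h^{-1}\nabla_zh=\partial_z+\lambda^{-1}C,\qquad h^{-1}\nabla_{\zb}h=\partial_{\zb}+B.
\end{equation}
Moreover:
\begin{enumerate}[\qquad a)]
\item $Y=hCh^{-1}$ is a formal Killing field on $T$ with values in $\g^\C\otimes\mck$.
\item The connection $\nabla^\flat=\nabla-\lambda^{-1}Y\ed z$ is flat. Its parallel transport $\Pi(z)$ from $0$ to $z\in\C$ lies in $G^\C(\mck)$, and
\[
\Pi(z+\gamma)=\Pi(z)\Pi(\gamma)\quad(\gamma\in\Lambda),\qquad Y(z)=\Pi(z)Y(0)\Pi(z)^{-1}.
\]
\item $\Pi(\Lambda)$ and $\exp(\C Y(0))$ generate a commutative subgroup $\Gamma\subset G^\C(\mck)$ which preserves the lattice $L_*(0)$.
\end{enumerate}
Here and below, $Y(0)$ and $L_*(0)$ denote the values at $z=0$.
\end{prop}
\begin{proof}
\textbf{Step 1.} By Atiyah \cite{Atiyah}, a semistable bundle of degree zero on $T$ is a sum of bundles $\ell\otimes(\C^r,\partial_{\zb}+J)$, with $\ell$ a flat unitary line bundle and $J$ a nilpotent Jordan block. Apply this to $L_*/\lambda L_*$. We obtain an initial choice of $h$ for which $h^{-1}\nabla_{\zb}h=\partial_{\zb}+\sum_{j\geq0}B_j\lambda^j$, with $B_0$ parallel and nilpotent.

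\textbf{Step 2.} Suppose $B_0,\dots,B_{j-1}$ are parallel. Replacing $h$ by $h(1+\lambda^js)$ leaves them unchanged and gives the recursion
\[
B_j\longmapsto B_j+\partial_{\zb}s+[B_0,s].
\]
By Lem.~\ref{lem:fourier} for $\End U$, we can choose $s$ to make $B_j$ parallel. The product of these corrections converges $\lambda$-adically.

Admissibility gives $h^{-1}\lambda\nabla_zh=\lambda\partial_z+C$ for a power series $C$. Flatness reads $\partial_{\zb}C+[B,C]=0$. By Lem.~\ref{lem:fourier}, $C$ is parallel and $[B,C]=0$. This proves \eqref{eq:normal}, and shows that $Y$ commutes with $\nabla$.

\textbf{Step 3.} Let $u(z)$ be the parallel transport of $U$. Then
\[
\Pi(z)=h(z)u(z)e^{-\zb B}h(0)^{-1},\qquad \exp(tY(0))=h(0)e^{tC}h(0)^{-1}.
\]
These formulae give all the claims except membership in $\g^\C\otimes\mck$ and $G^\C(\mck)$.

Let $w\in V^{\otimes p}\otimes(V^*)^{\otimes q}$ be $G$-invariant. Then $\nabla w=0$. By Lem.~\ref{lem:fourier} for the corresponding tensor bundle of $U$, the section $h^{-1}w$ is parallel. By \eqref{eq:normal} it is annihilated by $B$ and $C$. Hence $Yw=0$, and $\Pi(z)$ and $\exp(tY(0))$ fix $w$. A reductive subgroup of $\operatorname{GL}(V)$ is the stabilizer of its invariant tensors \cite[I, Prop.~3.1]{Deligne}. The remaining claims follow.
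\end{proof}

\subsection{Finite type}
The next lemma is the Pinkall-Sterling argument \cite{PS89}\cite{BFPP}.

\begin{lem}\label{lem:PS}
If there is a formal Killing field $\Theta+Y_1\lambda+Y_2\lambda^2+\cdots$ on $T$, then $\p$ is of finite type.
\end{lem}
\begin{proof}
Put $Y_0=\Theta$. The Killing field equation is
\begin{equation}\label{eq:killing}
D_zY_j+[\Theta,Y_{j+1}]=0,\qquad D_{\zb}Y_j-[\Theta^*,Y_{j-1}]=0.
\end{equation}
Each $Y_j$ therefore solves the elliptic Jacobi equation $D_{\zb}D_zY_j+[\Theta,[\Theta^*,Y_j]]=0$. The solution space on $T$ is finite dimensional, so some $Y_m$, $m\geq1$, is a linear combination of its predecessors. After multiplying the series by a polynomial in $\lambda$ with constant term $1$, we have $Y_m=0$. By \eqref{eq:killing}, $P=\sum_{j<m}Y_j\lambda^j$ is then a Killing field. Take $\xi$ to be the sum of $c\lambda^{-m}(1-\lambda)P$ and its conjugate on the unit circle.
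\end{proof}

\begin{lem}\label{lem:fixed}
Let $\Lambda'\subset\Lambda$ have finite index. Suppose a $G$-lattice $L_0$ is invariant under $\Pi(\Lambda')$ and $Y(0)$. Define $g:\C/\Lambda'\to\Omega G$ by $g(z)V_\mco=\Pi(z)L_0$. Then $\p\,g(-1)$ is a harmonic map of finite type, uniton equivalent to $\p$ on $\C/\Lambda'$.
\end{lem}
\begin{proof}
The lattice bundle $\Pi L_0$ is defined on $\C/\Lambda'$, and it is preserved by $\nabla^\flat$ and $Y$. It is admissible since $\lambda\nabla_z=Y+\lambda\nabla^\flat_z$. By Lem.~\ref{lem:admissible}, $g^{-1}\nabla g$ is the family of the harmonic map $\p\,g(-1)$. The same identity shows that the power series $g^{-1}Yg$ has constant term $\Theta'$, the coefficient of this new family. Apply Lem.~\ref{lem:PS}.
\end{proof}

\begin{cor}\label{cor:ft}
$\p$ is of finite type if and only if $t_V(\p)=0$.
\end{cor}
\begin{proof}
By Prop.~\ref{prop:descent}, $t_V=0$ if and only if $V_\mco$ is semistable. In that case take $L_*=V_\mco$, and apply Lem.~\ref{lem:fixed} to $L_0=V_\mco$, for which $g=1$.

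Conversely, suppose $\p$ is of finite type. The Killing fields $\xi$ of Defn.~\ref{defn:ft} with given $m,c$ form a finite dimensional affine space. Translations by $\Lambda$ act on it and preserve $\int_{S^1}|\xi|^2$, which is independent of $z$. The element of least norm is therefore defined on $T$. For this $\xi$, the operator $\nabla_z-c^{-1}\lambda^{m-1}\xi$ preserves $V_\mco$ and commutes with $\nabla_{\zb}$. Thus $V_\mco/\lambda V_\mco$ is flat, and hence semistable.
\end{proof}

\part{Reduction to finite type}
\section{Uniton charge}\label{sec:charge}
In this section $G$ is simple. The group $\Gamma$ of Prop.~\ref{prop:Y} preserves a lattice, but it need not preserve a $G$-lattice. We measure the failure by a homology class in an affine flag variety.

\begin{defn}\label{defn:charge}
The \textbf{uniton charge} of a harmonic torus $\p:T\to G$ is
\[
\nu(\p)=t_V(\p)/j_V\in\mathbb Q_{\geq0},
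\]
where $V$ is a nontrivial unitary representation of the universal cover $\tilde G$.
\end{defn}
Independence of $V$ is part of Prop.~\ref{prop:order}. In particular, $\nu$ depends only on the $\g$-valued form $\p^{-1}\ed\p$.

\subsection{Affine flag varieties}
Set $\mcg=\tilde G^\C(\mck)$. Let $\alpha_1^\vee,\dots,\alpha_r^\vee$ be the simple coroots, and let $\alpha_0^\vee$ be the coroot of the lowest root. The \textbf{comarks} $m_i$ are defined by $m_0=1$ and $\sum m_i\alpha_i^\vee=0$.

For $I\subsetneq\{0,\dots,r\}$, let $P_I\subset\mcg$ be the standard parahoric subgroup, and let $H_I$ be its reductive quotient. The following facts are in \cite{BT}\cite[\S3]{Tits} and \cite[Ch.~8]{PrS}\cite{Mitchell}.

\begin{enumerate}[\quad({P}1)]
\item A subgroup of $\mcg$ which preserves a lattice in a faithful representation is contained in a conjugate of some $P_I$. Each $P_I$ preserves a lattice in every representation.
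\item $H_I$ is connected, with the same maximal torus as $\tilde G^\C$ and with simple coroots $\alpha_i^\vee$, $i\in I$. The preimage in $P_I$ of a Borel subgroup of $H_I$ is conjugate to $P_\emptyset\subset\tilde G^\C(\mco)$.
\item $X_I=\mcg/P_I$ is a connected CW complex with cells of even dimension. The projection $L\tilde G\to X_I$ is a principal bundle whose group $L\tilde G\cap P_I$ is a maximal compact subgroup of $H_I$.
\end{enumerate}

By (P3), $H_2(X_I,\Z)=\pi_2(X_I)$ is torsion free. The homotopy sequence gives
\begin{equation}\label{eq:sequence}
0\longrightarrow\Z\,\mathbf c\longrightarrow H_2(X_I,\Z)\stackrel{\partial}{\longrightarrow}\pi_1(H_I)\longrightarrow0,
\end{equation}
where $\mathbf c$ is the generator of $\pi_2(L\tilde G)=\pi_2(\Omega\tilde G)$ chosen in Sec.~\ref{sec:lattices}. By (P2),
\begin{equation}\label{eq:pi1}
\pi_1(H_I)=\Big(\bigoplus_{i\notin I}\Z\Big)\Big/\,\Z\,(m_i)_{i\notin I}.
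\end{equation}
Its torsion subgroup is cyclic of order $\gcd\{m_i\mid i\notin I\}$.

\subsection{Denominator of the charge}
Apply Prop.~\ref{prop:Y} to a faithful representation of $\tilde G$. By (P1), $\Gamma\subset qP_Iq^{-1}$ for some $q\in\mcg$ and some $I$. Let $\rho:\Gamma\to H_I$ be the induced homomorphism. For an oriented basis $\gamma_1,\gamma_2$ of $\Lambda$, set
\[
a=\rho(\Pi(\gamma_1)),\qquad b=\rho(\Pi(\gamma_2)).
\]
These elements commute. Let $\mathfrak o\in\pi_1(H_I)$ be the commutator of their lifts to the universal cover. It is central in the semisimple factor of that cover, so it has finite order.

\begin{prop}\label{prop:order}
The number $t_V(\p)/j_V$ is independent of $V$. Its denominator is the order of $\mathfrak o$.
\end{prop}
\begin{proof}
The formula $f(z)=\Pi(z)qP_I$ defines a continuous map $f:T\to X_I$. Consider the pull-back by $f$ of the principal $H_I$-bundle over $X_I$. Its topological class in $\pi_1(H_I)$ is $\partial f_*[T]$. On the other hand, $\Pi(z)q$ trivializes it over $\C$, with constant transition elements $\rho(\Pi(\gamma))$. It is thus the flat bundle defined by $a,b$, and its class is $\pm\mathfrak o$.

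Let $k$ be the order of $\mathfrak o$. By \eqref{eq:sequence},
\begin{equation}\label{eq:class}
k\,f_*[T]=p\,\mathbf c
\end{equation}
for an integer $p$. Since $H_2(X_I,\Z)$ is torsion free, a common factor of $k$ and $p$ could be cancelled, contradicting the minimality of $k$. Hence $\gcd(p,k)=1$.

Now let $V$ be any nontrivial representation, and choose a $P_I$-invariant lattice $L_I\subset V_\mck$. The family $gP_I\mapsto gL_I$ defines a degree homomorphism $H_2(X_I,\Z)\to\Z$. By \eqref{eq:deg}, its value on $\mathbf c$ is $j_V$. Its value on $f_*[T]$ is the degree of the lattice bundle $L=\Pi qL_I$. This bundle is $\nabla^\flat$-parallel and $\nabla^\flat_{\zb}=\nabla_{\zb}$. So $L$ is holomorphic and $L/\lambda L$ is flat, hence semistable. Therefore $\deg L=t_V(\p)$, and \eqref{eq:class} gives $t_V(\p)/j_V=p/k$.
\end{proof}

\begin{lem}\label{lem:borel}
If $\mathfrak o$ is trivial, then $\rho(\Gamma)$ lies in a Borel subgroup of $H_I$.
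\end{lem}
\begin{proof}
The group $\rho(\exp\C Y(0))$ is divisible, so its Zariski closure $Z$ is connected. Pass to a finite cover $H$ of $H_I$ which is the product of a torus and a simply connected group. Lift $a,b$, and replace $Z$ by the identity component of its preimage. The lifts of $a,b$ commute by hypothesis. By connectedness, $Z$ is still commutative and commutes with them.

Take the Jordan decompositions $a=a_sa_u$, $b=b_sb_u$ and $Z=Z_s\times Z_u$, where $Z_s$ is a torus. The centralizer of $a_s$ in $H$ is connected and reductive, by Steinberg's theorem \cite[Thm.~8.1]{Steinberg}. The centralizer of the torus $Z_s$ within it is again connected and reductive, and it contains $b_s$. A maximal torus of this group through $b_s$ contains $a_s$, $b_s$ and $Z_s$.

Let $H'$ be the identity component of the joint centralizer of $a_s,b_s,Z_s$. It contains that torus, so $a_s,b_s,Z_s$ lie in the center of $H'$. The closed subgroup generated by $a_u,b_u,Z_u$ is commutative and unipotent, hence connected. It lies in a Borel subgroup of $H'$, which also contains the center of $H'$. This connected solvable group lies in a Borel subgroup of $H$.
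\end{proof}

\subsection{Integrality criterion}
\begin{thm}\label{thm:main}
Let $\p$ be a harmonic torus in a compact simple Lie group $G$, and let $k$ be the denominator of $\nu(\p)$.
\begin{enumerate}[\qquad a)]
\item $\p$ is of finite type if and only if $\nu(\p)=0$.
\item $\p$ is uniton equivalent to a torus of finite type if and only if $k=1$.
\item The pull-back of $\p$ to a $d$-fold covering torus is uniton equivalent to a torus of finite type if and only if $k$ divides $d$.
\item $k$ divides one of the comarks of $G$.
\end{enumerate}
\end{thm}
\begin{proof}
a) This is Cor.~\ref{cor:ft}.

b) Suppose $\nabla'=g^{-1}\nabla g$ with $g:T\to\Omega G$, and let $V$ be a faithful representation of $G$. Multiplication by $g$ carries semistable lattice bundles for $\p'$ to those for $\p$. Hence
\[
t_V(\p)=t_V(\p')+\deg(gV_\mco).
\]
By \eqref{eq:index}, $\nu(\p)-\nu(\p')\in\Z$. If $\p'$ is of finite type, then $k=1$ by a).

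Conversely, suppose $k=1$. Then $\mathfrak o$ is trivial by Prop.~\ref{prop:order}. By Lem.~\ref{lem:borel} and (P2), $\Gamma\subset q'\tilde G^\C(\mco)q'^{-1}$ for some $q'\in\mcg$. In a faithful representation $V$ of $\tilde G$, the lattice $q'V_\mco$ is then invariant under $\Pi(\Lambda)$ and all $\exp(tY(0))$, hence under $Y(0)$. Lem.~\ref{lem:fixed} gives $g:T\to\Omega\tilde G$, and its projection to $\Omega G$ is the required equivalence.

c) By \eqref{eq:normal}, the bundle $L_*/\lambda L_*$ is flat. The pull-back of $L_*$ is therefore semistable, and its degree is multiplied by $d$. The pulled back map has charge $d\,\nu(\p)$, and b) applies.

d) Combine Prop.~\ref{prop:order} with \eqref{eq:pi1}.
\end{proof}

\section{Symmetric spaces}\label{sec:symmetric}
Let $G$ be any compact connected Lie group with an involution $\sigma$, and recall $N_\sigma=\{x\mid\sigma(x)=x^{-1}\}$. We show that on a finite cover the reduction can be made compatible with $\sigma$. The two maps may lie in different components of $N_\sigma$, as already happens for unitons in Grassmannians.

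\begin{thm}\label{thm:symmetric}
Let $\p:T\to N_\sigma$ be harmonic. On some finite cover of $T$, it is uniton equivalent to a harmonic map of finite type with values in $N_\sigma$.
\end{thm}
\begin{proof}
Let $V$ be a faithful unitary representation of $G\rtimes\langle\sigma\rangle$, and regard $\sigma$ as an operator on $V$. The product $\psi=\sigma\p$ satisfies $\psi^2=1$. Hence it anticommutes with $\psi^{-1}\ed\psi=\p^{-1}\ed\p$. By \eqref{eq:family}, the involution
\[
(\tau v)(\lambda)=\psi\,v(-\lambda)
\]
commutes with $\nabla$.

\textbf{Step 1.} \emph{$\tau$ commutes with $\nabla^\flat$ and anticommutes with $Y$.}
In the notation of Prop.~\ref{prop:Y}, the series $\kappa=h(\lambda)^{-1}\psi\,h(-\lambda)$ satisfies
\[
\partial_{\zb}\kappa+B(\lambda)\kappa-\kappa B(-\lambda)=0.
\]
By Lem.~\ref{lem:fourier} it is parallel. Thus $\tau$ commutes with $\nabla_z^\flat=h\partial_zh^{-1}$, and therefore with $\lambda^{-1}Y$.

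It follows that $L=L_*+\tau L_*$ is a lattice bundle invariant under $\nabla^\flat,Y,\tau$. Choose $m$ with $\lambda^mL\subset V_\mco\subset\lambda^{-m}L$. On the flat bundle $\mathcal E=\lambda^{-m}L/\lambda^mL$, let $Y=Y_s+Y_n$ be the Jordan decomposition. Both parts are parallel and anticommute with $\tau$.

\textbf{Step 2.} \emph{$Y_s$ preserves $V_\mco/\lambda^mL$.}
On sections of $\mathcal E$ we have
\[
\lambda\nabla_z=Y_s+(Y_n+\lambda\nabla_z^\flat).
\]
The first summand is diagonalizable with finitely many eigenvalues. The second is nilpotent and commutes with the first. So $Y_s$ is a polynomial in $\lambda\nabla_z$, which preserves $V_\mco$.

\textbf{Step 3.} \emph{An invariant $G$-lattice.}
Work at $z=0$. By (L2), the $G$-lattices between $\lambda^mL(0)$ and $\lambda^{-m}L(0)$ form a projective variety $\mathcal X$. It is preserved by the Zariski closure of $\Gamma$ in $\operatorname{GL}(\mathcal E_0)$, which contains $\exp(\C Y_n)$.

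Let $A$ be the identity component of the Zariski closure of $\Pi(\Lambda)$. Let $\Lambda'\subset\Lambda$ be its preimage, a subgroup of finite index. The points of $\mathcal X$ invariant under $\tau$ and $Y_s$ form a closed $A$-stable subvariety. It contains $V_\mco$ by Step 2. Borel's fixed point theorem gives an $A$-fixed point $L_1$ in it. Set
\[
L_0=\lim_{t\to\infty}\exp(tY_n)L_1\in\mathcal X.
\]
The limit exists because the orbit map is algebraic in $t\in\C$, and so extends to $\C P^1$. The lattice $L_0$ is invariant under $A$, $Y_s$ and $Y_n$. It is invariant under $\tau$ as well, since $\tau\exp(tY_n)L_1=\exp(-tY_n)L_1$.

\textbf{Step 4.}
Apply Lem.~\ref{lem:fixed} to $L_0$. By Step 1 the lattice bundle $gV_\mco$ is $\tau$-invariant. By (L1), $\psi\,g(-\lambda)=g(\lambda)\psi'$ with $\psi'$ independent of $\lambda$. Setting $\lambda=\pm1$ gives $\psi'=\psi\,g(-1)$ and $\psi=g(-1)\psi'$. Hence $\psi'^2=\psi^2=1$, which says that $\p\,g(-1)$ lies in $N_\sigma$.
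\end{proof}

\begin{rem}
For the involution of $G\times G$ which exchanges the factors, $N_\sigma=\{(x,x^{-1})\}\simeq G$. The theorem thus includes every compact connected Lie group.
\end{rem}

\part{Fractional charge}
\section{A harmonic torus of charge one half}\label{sec:example}
Let $T=\C/\Z[\im]$. We first construct four families of flat connections with constant coefficients. Each preserves a symmetric form whose determinant has a simple zero at $\lambda=0$. A single uniton of odd degree then removes the four zeros at once.

\subsection{Building blocks}
We use rank one unitary perturbations in the manner of Clark \cite{Clark}. Set
\[
s=\tfrac13(1+2\sqrt2\,\im),\qquad S=\diag(1,s,\bar s),\qquad v=\tfrac14(\sqrt2,\sqrt7,\sqrt7)^t,
\]
\begin{equation}\label{eq:WMb}
W=S\big(1+(\lambda-1)vv^t\big)S,\qquad
M=\begin{pmatrix}0&W\\1&0\end{pmatrix},\qquad
\mathbf b=\begin{pmatrix}1&0\\0&-W\end{pmatrix}.
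\end{equation}
Since $|s|=|v|=1$, the matrices $W,M$ are unitary for $|\lambda|=1$. The matrices $W,\mathbf b$ are symmetric, and $M^t\mathbf b+\mathbf bM=0$. From $s^2+\bar s^2=-\frac{14}9$ and the determinant formula for a rank one perturbation,
\[
\det(w-W)=(w-1)\big(w^2+\tfrac{14}9w+1\big)-(\lambda-1)\big(1-\tfrac59w^2\big).
\]
Hence
\begin{equation}\label{eq:charpoly}
9\det(\mu-M)=\mu^2(9\mu^4-5)-\lambda(9-5\mu^4).
\end{equation}
The eigenvalues of $M$ at $\lambda=1$ are $\pm1,\pm s,\pm\bar s$. At $\lambda=-1$ they are these numbers multiplied by $\im$.

Consider the odd rational functions
\[
a_+=\frac{28\mu}{9\mu^4-5},\qquad a_-=\frac{6(1+\mu^4)}{\mu(9\mu^4-5)},
\]
\[
a_1=\tfrac{1+\im}2a_++\tfrac{1-\im}2a_-,\qquad a_\im=\im\,(a_1+a_++a_-).
\]
The identity $9s^2-5\bar s^2=-\frac{28}3\bar s$ gives their values.
\begin{equation}\label{eq:values}
\begin{array}{c|cccc}
\mu&1&s,\ \bar s&\im&\im s,\ \im\bar s\\ \hline
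a_+&7&-3&7\im&-3\im\\
a_-&3&1&-3\im&-\im\\
a_1&5+2\im&-1-2\im&-5+2\im&1-2\im\\
a_\im&-2+15\im&2-3\im&-6-5\im&6+\im
\end{array}
\end{equation}

For $\epsilon\in\{0,1,\im,1+\im\}$, define matrices $\eta_\epsilon,\mathbf b_\epsilon$ of size $n_\epsilon$ as follows.
\begin{itemize}
\item For $\epsilon=1,\im$, take $n_\epsilon=6$, $\mathbf b_\epsilon=\mathbf b$ and $\eta_\epsilon=a_\epsilon(M)$.
\item For $\epsilon=1+\im$, take $n_\epsilon=2$ and use the same formulae, with $W$ in \eqref{eq:WMb} replaced by the scalar $\lambda$ and with $a_{1+\im}=(1+\im)/\mu$.
\item For $\epsilon=0$, take $n_0=1$, $\mathbf b_0=\lambda$ and $\eta_0=0$.
\end{itemize}
Let $\ell_\epsilon$ be the complexified flat real line bundle with holonomy $\gamma\mapsto(-1)^{\Im(\epsilon\gamma)}$. These are the four sign characters of $\Z[\im]$. On $\ell_\epsilon\otimes\C^{n_\epsilon}$ set
\[
\nabla^\epsilon=\ed+\frac\pi2\big(\eta_\epsilon\,\ed z-\eta_\epsilon^\dagger\,\ed\zb\big),\qquad
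\eta_\epsilon^\dagger(\lambda)=\eta_\epsilon(1/\bar\lambda)^*.
\]

\begin{lem}\label{lem:blocks}
The matrix $\eta_\epsilon$ involves only $\lambda^{-1}$ and $\lambda^0$. The connection $\nabla^\epsilon$ is flat, preserves $\mathbf b_\epsilon$, is unitary for $|\lambda|=1$, and has trivial holonomy at $\lambda=\pm1$.
\end{lem}
\begin{proof}
The case $\epsilon=0$ is clear. Otherwise $\eta_\epsilon$ is a linear combination of the matrices $(M-p)^{-1}$, where $p$ runs over the poles of $a_\epsilon$, all simple. For each such $p$, $\det(M-p)$ is a nonzero multiple of $\lambda$; for $n_\epsilon=6$ this is \eqref{eq:charpoly}. The adjugate of $M-p$ has degree at most one in $\lambda$, because the coefficient of $\lambda$ in $M$ has rank one. This proves the first claim.

On the unit circle $M^*=M^{-1}$. So $\eta_\epsilon$ and $\eta_\epsilon^\dagger$ are both odd rational functions of $M$. They therefore commute and are skew for $\mathbf b_\epsilon$. For $|\lambda|=1$, the holonomy along $\gamma$ acts on the $\mu$-eigenspace of $M$ by
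\begin{equation}\label{eq:holonomy}
\exp\Big(-\pi\im\,\Im\big((a_\epsilon(\mu)-\epsilon)\gamma\big)\Big).
\end{equation}
At $\lambda=\pm1$ we have $a_\epsilon(\mu)\equiv\epsilon\bmod2\Z[\im]$. This follows from \eqref{eq:values} for $\epsilon=1,\im$, and from $\mu^4=1$ for $\epsilon=1+\im$.
\end{proof}

\subsection{The uniton}
Let $(E,\hat\nabla,\hat{\mathbf b})$ be the direct sum of the four blocks. It has rank $6+6+2+1=15$. By \eqref{eq:WMb}, a constant unitary change of basis puts each $\mathbf b_\epsilon$ in the form $\diag(1,\dots,1,\lambda)$. Then
\[
E=E'\oplus E'',\qquad \hat{\mathbf b}=\mathbf b'\oplus\lambda\mathbf b'',\qquad
E''=\ell_0\oplus\ell_1\oplus\ell_\im\oplus\ell_{1+\im}.
\]
Here $E',E''$ are complexified flat Euclidean bundles with bilinear forms $\mathbf b',\mathbf b''$.

\begin{lem}\label{lem:F}
$E''$ has an isotropic holomorphic subbundle $F$ of rank $2$ and degree $-1$.
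\end{lem}
\begin{proof}
The product of the four characters is trivial. So $E''$ is oriented, and $\Lambda^2_+E''\simeq\ell_1\oplus\ell_\im\oplus\ell_{1+\im}$. Isotropic line subbundles of $\Lambda^2_+E''$ are of the form $\Lambda^2F$ with $F$ isotropic of rank $2$.

Let $e_1,e_2,e_3$ be the half-period values of the Weierstra\ss\ function $\wp$. The meromorphic functions $f_j=\sqrt{\wp-e_j}$ transform by the three nontrivial sign characters. They have simple poles exactly at the lattice points, and no common zero. Choose $c_j$ with
\[
c_1^2=e_2-e_3,\qquad c_2^2=e_3-e_1,\qquad c_3^2=e_1-e_2.
\]
Then $\sum c_j^2f_j^2=0$. Thus $(c_jf_j)$ is an isotropic meromorphic section of $\Lambda^2_+E''$ with one simple pole and no zero. It spans a line bundle of degree $-1$.
\end{proof}

\begin{thm}\label{thm:example}
Let $G$ be $\SO(n)$ or $\Spin(n)$ with $n\geq15$, or $E_8$. There exists a harmonic map $\C/\Z[\im]\to G$ with $\nu=\frac12$. It is not uniton equivalent to any torus of finite type in $G$, even after passing to the adjoint group.
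\end{thm}
\begin{proof}
\textbf{Step 1.} \emph{An admissible lattice bundle.}
The operators $\lambda\hat\nabla_z$ and $\hat\nabla_{\zb}$ preserve $E_\mco=E\otimes\mco$. They therefore preserve its $\hat{\mathbf b}$-dual $E_\mco+\lambda^{-1}E''$. In each block, the quotient of these two lattices is a line on which the residue of $\mathbf b_\epsilon$ is nondegenerate. The skew matrices $\lambda\eta_\epsilon$ and $\eta_\epsilon^\dagger$ act on this line by zero. Hence the two operators induce $0$ and $\partial_{\zb}$ on the quotient $E''$.

Since $F$ is holomorphic, both operators preserve
\[
E_\mco+\lambda^{-1}F=gE_\mco,\qquad g=\lambda^{-1}\pi_F+\pi_F^\perp.
\]

\textbf{Step 2.} \emph{The harmonic map.}
Set $\nabla=g^{-1}\hat\nabla g$. The decomposition $E''=F\oplus\bar F$ is Hermitian orthogonal, and both summands are isotropic. So $g$ pulls $\hat{\mathbf b}$ back to $\mathbf b'\oplus\mathbf b''$. For $|\lambda|=1$, the connection $\nabla$ preserves this form and the Hermitian metric. It is thus a metric connection on the underlying real bundle.

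By Lem.~\ref{lem:blocks}, there is a global real orthonormal frame which is parallel at $\lambda=1$. By Step 1 and the proof of Lem.~\ref{lem:admissible}, $\nabla$ has the form \eqref{eq:family} in this frame. It is flat, and its holonomy at $\lambda=-1$ is trivial. It is therefore the family of a harmonic map $\p:T\to\SO(15)$.

\textbf{Step 3.} \emph{The charge.}
Use the frame to identify $E$ with $V=\C^{15}$. The lattice bundle $L=g^{-1}V_\mco$ is holomorphic for $\nabla$. Its reduction $L/\lambda L$ is $E$ with the operator $\hat\nabla_{\zb}$ at $\lambda=0$. This operator has constant coefficients and commutes with $\partial_z$. So the reduction is flat, and $L$ is semistable.

Since $V_\mco/L\simeq F$, we get
\[
t_V(\p)=\deg L=-\deg F=1.
\]
The vector representation of $\SO(15)$ has Dynkin index $2$. Hence $\nu(\p)=\frac12$.

\textbf{Step 4.} \emph{$\p$ lifts to $\Spin(15)$.}
Fix $\gamma\in\Z[\im]$, and let $\lambda$ run from $1$ to $-1$ along the upper half circle. The holonomy of $\nabla$ along $\gamma$ traces a loop in $\SO(15)$. Parallel transport along the segments $[0,t\gamma]$ shows that this loop and $\p|_\gamma$ have the same class in $\pi_1(\SO(15))=\Z/2$.

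By \eqref{eq:charpoly}, $\lambda$ is a Blaschke product in $\mu$. So the eigenvalues of $M$ remain distinct and move counterclockwise, each to the next eigenvalue for $\lambda=-1$. As $\frac\pi4<\arg s<\frac\pi2$, the motion is
\[
\bar s\to-\im s,\qquad 1\to\im\bar s,\qquad s\to\im,
\]
together with the negatives. In the block of rank two it is $\pm1\to\pm\im$.

The form $\mathbf b_\epsilon$ pairs the eigenline for $\mu$ only with that for $-\mu$, so these two lines span a real plane. The holonomy is thus a product of rotations in seven continuously varying orthogonal planes, with angles given by \eqref{eq:holonomy}. Its class is the total winding number modulo $2$, namely $\frac12\Im(\gamma\Delta)$. Here $\Delta$ is the sum of the increments of $a_\epsilon(\mu)$ over the seven planes. By \eqref{eq:values}, the blocks $\epsilon=1,\im,1+\im$ give
\[
\Delta=(-8+4\im)+(-8-14\im)+(-2\im)=-16-12\im\in4\Z[\im].
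\]
The class is zero for every $\gamma$, so $\p$ lifts.

\textbf{Step 5.}
The homomorphisms $\Spin(15)\to\Spin(n)\to\SO(n)$ and $\Spin(15)\subset\Spin(16)\to E_8$ induce isomorphisms on $\pi_3$. Composing with them preserves harmonicity. It also preserves $\nu$, since for a representation $V$ of the larger group both $t_V$ and $j_V$ are unchanged by restriction. The charge is the same in the adjoint group. The last assertion follows from Thm.~\ref{thm:main}~b).
\end{proof}

\begin{rem}
No finite sequence of flag transforms connects these tori to a torus of finite type. By Thm.~\ref{thm:main}~c), they become uniton equivalent to tori of finite type exactly on the covers of even degree. In particular, the cover in Thm.~\ref{thm:symmetric} cannot be omitted.
\end{rem}

\end{document}
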